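# Convex hypersurfaces in Alexandrov spaces are Alexandrov spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the graph of a concave function over an Alexandrov space of curvature ≥ κ, where κ ≤ 0, has curvature ≥ κ in its intrinsic metric. We deduce that, for every κ, convex hypersurfaces, boundaries and codimension-one extremal faces inherit the lower curvature bound of the ambient space. No smoothability or polyhedrality is assumed.

## 1. Introduction

A CBB(κ) space is a complete finite-dimensional length space of curvature ≥ κ. By the Gauss formula, a smooth convex hypersurface inherits the lower curvature bound of the ambient manifold. Whether this holds in Alexandrov spaces is a long-standing problem [CDM, Problem 4.1], [P07, §9]. Its strongest forms are the boundary conjecture [BGP, 13.4] and the question of Perelman and Petrunin on intrinsic metrics of primitive extremal subsets [PP, 6.1]. The latter has a negative answer in codimension at least three [P97] and in codimension two [Fu].

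The best previous positive results cover:

- convex hypersurfaces in Riemannian manifolds (Buyalo [Bu]; the sharp bound is due to Alexander, Kapovitch and Petrunin [AKP]);
- boundaries of orbit spaces and leaf spaces (Grove, Moreno and Petersen [GMP]);
- convex bodies in noncollapsed limits of Riemannian manifolds (Lebedeva [Le]);
- boundaries of polyhedral spaces (Lebedeva and Vorobyeva [LV]).

We settle the general case.

**Theorem A.** *Let X be CBB(κ) with κ ≤ 0, let Ω ⊂ X∖∂X be open, and let f: Ω → ℝ be locally Lipschitz and concave. Then the graph of f in X×ℝ, with its intrinsic metric, locally has curvature ≥ κ.*

A *face* of X is an extremal subset F ⊂ ∂X that is the closure of its relative interior in ∂X.

**Theorem B.** *Let X be CBB(κ), with κ ∈ ℝ and dim X ≥ 2. Then every component of ∂X, and more generally of any face of X, is CBB(κ) in its intrinsic metric.*

Closed convex subsets of X are themselves CBB(κ), so Theorem B covers all convex hypersurfaces.

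**Method.** The starting point is the key observation in Su, Sun and Wang's study of glued spaces that are suspensions [SSW, Theorem A and Lemma 1.2]. A first-variation inequality that holds in all boundary directions is forced to be an equality, and equality splits the space. They prove this with the Liberman lemma and induction on spaces of directions.

We use a weighted version with infinitely many distance functions. It shows that suitably perturbed minimization problems have their minima where the space is infinitesimally Euclidean and the hypersurface is infinitesimally flat. We then perform a second variation along polygons, moving both the vertices and the times at which they are visited. Moving the times replaces the second fundamental form in the Gauss formula.

We also borrow three other ideas. Studying graphs was proposed in [P07, §9]. The transport in Step 3 below adapts [P98]. Perturbing a minimum to a regular point is an idea of Petrunin, used in [ZZ].

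## 2. Preliminaries

Until §5 let κ = −K ≤ 0. Define sn by sn″ = K sn, sn(0) = 0, sn′(0) = 1. Put cs = sn′ and md(t) = ∫₀ᵗ sn, so that md″ = cs = 1 + K md. A function is λ-concave if its second derivative along unit-speed geodesics is at most λ.

We use the following standard facts [BGP, BBI, Per, P07].

- Globalization and doubling hold, and homeomorphisms of Alexandrov spaces preserve the boundary.
- The map $\log_y$ is noncontracting into the κ-cone over the space of directions. In particular, on bounded sets,
$$|qz|^2\le |qy|^2-2\langle\log_yq,\log_yz\rangle+C|yz|^2.\tag{1}$$
- A λ-concave function F has concave differentials, and $F(z)\le F(y)+d_yF(\log_yz)+\lambda|yz|^2/2$.
- On a CBB(0) cone, each function −⟨q,·⟩ is concave, and the vectors that have opposites form a Euclidean factor.
- A Euclidean cone minus its vertex locally has curvature ≥ 0 if and only if its link locally has curvature ≥ 1. The cone over a CBB(1) space of diameter at most π is CBB(0).

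Fix a nonprincipal ultrafilter and write ε = εⱼ = 1/j. All blow-ups and limits in j are taken along this ultrafilter. A sequence $y^j$ *represents* $w\in T_y$ if $\varepsilon^{-1}\log_yy^j\to w$.

**Lemma 1 (forced equality).** *Let T be a CBB(0) cone without boundary. All functions below are Lipschitz and positively homogeneous.*

*(a) Suppose the $F_k$ are concave, have summable Lipschitz constants, and satisfy $\sum F_k\ge0$. Then $\sum F_k=0$ and each $F_k$ is affine along geodesics.*

*(b) Suppose ℓ is affine, |ℓ| ≤ |·|, and ℓ(ξ) = 1 for a unit vector ξ. Then ℓ(s) = −1 for some unit vector s.*

*Proof.* Every concave homogeneous F has a supporting vector s, meaning F ≤ −⟨s,·⟩ [P07, 1.3.7].

In (a), apply this to the sum and evaluate at s. This gives s = 0, so the sum vanishes. Each $-F_k$ is then a sum of concave functions.

In (b), evaluation at ξ gives |s| ≥ 1, and evaluation at s gives −|s| ≤ ℓ(s) ≤ −|s|². ∎

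### The exterior of the graph

Theorem A is local. By doubling, shrinking Ω and extending f, we may assume that ∂X = ∅ and that f is Lipschitz on X and concave on Ω. Put n = dim X and
$$Y=X\times\mathbb R,\qquad u(x,h)=f(x)-h,\qquad \Gamma=\{u=0\},\qquad E=\{u\le0\}.$$
The length metric d of E is bi-Lipschitz to the ambient metric. Subscripts x and h denote horizontal and vertical components of vectors.

Fix a small ball B centered on Γ such that u is concave on a much larger ball. Points under discussion are taken so near the center that all shortest paths between them stay well inside B. For z ∈ Γ, let $\Gamma_z=\{d_zu=0\}\subset T_zY$, with its own length metric. This is a Euclidean cone homeomorphic to a tangent cone of X.

**Lemma 2.**

*(a) Shortest paths in E between points of Γ lie in Γ.*

*(b) If u(q) > 0 and |q·|²/2 is λ-concave on B, then it is λ-concave along unit-speed shortest paths in E.*

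*(c) Let p ≠ z lie in Γ. A shortest path from z to p blows up at z to a ray tξ in $\Gamma_z$. If $z^j\in\Gamma$ represents ζ, then*
$$\lim\varepsilon^{-1}\big(d(p,z^j)-d(p,z)\big)\le-\langle\xi,\zeta\rangle_{\Gamma_z}.\tag{2}$$

*Proof.* (a) A maximal subarc in {u < 0} is a local geodesic of Y. On it, u is concave and vanishes at both ends, which is impossible.

(b) The gradient of |q·| at z is polar to the set of directions ξ from z to q. Hence $du(\nabla|q\cdot|)+\inf_\xi du(\xi)\le0$ [P07, §1.3]. Concavity gives du(ξ) > 0 wherever u(z) < u(q). So the gradient flow of |q·|²/2 locally preserves E. The proof of the generalized Liberman lemma [P07, §2.3] shows that a λ-concave function whose gradient flow preserves a closed set is λ-concave along the shortest paths of that set.

(c) A path in $\Gamma_z$, raised slightly, lies in {du < 0}. Approximate it by a broken geodesic and lift this to the rescalings of E. It follows that limits of rescaled d-distances are at most the corresponding distances in $\Gamma_z$.

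The blown-up path is therefore 1-Lipschitz and at distance t from the vertex at time t, so it is a ray tξ. By the triangle inequality, the left side of (2) is at most $d_{\Gamma_z}(t\xi,\zeta)-t$. Let t → ∞. ∎

### A two-point inequality

Let x and y be joined by a unique geodesic of length ℓ in a CBB(κ) space, and suppose $T_x$ is Euclidean. Let $w^\parallel$ denote the component of a vector along this oriented geodesic, and put $|w^\perp|^2=|w|^2-(w^\parallel)^2$. For sequences $x^j,y^j$ representing w, w′, set
$$J=\lim\varepsilon^{-2}\big(|x^jy^j|^2-\ell^2+2\langle\log_xy,\log_xx^j\rangle+2\langle\log_yx,\log_yy^j\rangle\big).$$

**Lemma 3.** *Fix $(y^j)$ and suppose J > −∞ for every $(x^j)$. There is $D\in T_x$, depending only on $(y^j)$, with $D^\parallel=w'^\parallel$ and*
$$J\le(w^\parallel-w'^\parallel)^2+\frac{\ell}{\operatorname{sn}\ell}\big(|w^\perp|^2+|w'^\perp|^2-2\langle w^\perp,D^\perp\rangle\big)+\frac{K\ell^2}2\big(|w^\perp|^2+|w'^\perp|^2\big).\tag{3}$$
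*The correspondence w′ ↦ D is noncontracting, and the constant sequence gives D = 0. In particular β := |D|² − |w′|² ≥ 0, and for small ℓ,*
$$J\le|w-D|^2-\tfrac12\beta+\tfrac12K\ell^2\big(|w^\perp|^2+|w'^\perp|^2\big).\tag{4}$$

*Proof.* If ℓ = 0, take D = w′ and any axis for the components. Otherwise map all points to the model space by $z\mapsto\tilde z=\exp_{\tilde x}\log_xz$. This map is noncontracting.

The vectors $\varepsilon^{-1}(\log_xy^j-\log_xy)$ have a finite limit. If they did not, we could take w to be their limiting direction, and two applications of (1) would give J = −∞.

Let D be $\lim\varepsilon^{-1}\log_{\tilde y}\tilde y^j$, parallel translated to $\tilde x$. Noncontraction is immediate. The identity $|\tilde x\tilde y^j|=|xy^j|$ and the first variation formula give $D^\parallel=w'^\parallel$. Taylor's formula in the model space gives
$$|x^jy^j|^2\le|\tilde x^j\tilde y|^2+|xy^j|^2-\ell^2-2\varepsilon^2\Big(w^\parallel D^\parallel+\frac\ell{\operatorname{sn}\ell}\langle w^\perp,D^\perp\rangle\Big)+o(\varepsilon^2).$$
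Expand the first term by the cosine law, and bound the second by hinge comparison at y. The quadratic coefficients are 1 in the parallel direction and ℓ cs ℓ/sn ℓ in the perpendicular directions. Finally, ℓ(cs ℓ − 1)/sn ℓ ≤ Kℓ²/2. ∎

## 3. The concavity estimate

**Proposition 4.** *Let p and z₀ = (x₀,h₀) be distinct points of Γ. Let λ > cs d(p,z₀), and let χ be a quadratic polynomial with χ″ = λ. Suppose that, for some r > 0 and all x near x₀, the function*
$$h\mapsto\operatorname{md}d(p,(x,h))-\chi(h),\qquad f(x)\le h\le h_0+r,$$
*attains its minimum only at h = f(x). Then*
$$F(x)=\operatorname{md}d\big(p,(x,f(x))\big)-\chi(f(x))$$
*is λ-concave near x₀.*

*Proof.* Choose a small closed ball O about x₀ on which the hypothesis holds, |f − h₀| < r, and d(p,(x,f(x))) ∈ (L₀,L₁), where L₀ > 0 and cs L₁ < λ. Put Π = O×[h₀−r, h₀+r].

Suppose F is not λ-concave along a unit-speed geodesic σ in the interior of O. Then there is a quadratic θ with θ″ = λ′ > λ such that F∘σ − θ attains its minimum only at interior parameters. Define Φ by Φ(L²/2) = md L, and consider
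$$\Phi(\mathcal A)-\chi(h)+\frac{|x\,\sigma(s)|^2}{2\delta}-\theta(s).\tag{5}$$
Here $\mathcal A=\frac12\int_0^1|\gamma'|^2$, and γ runs in E from p to (x,h) ∈ Π.

At every minimizer, h = f(x) and |xσ(s)| < C₁δ, where C₁ = 2 Lip F + 1. Fix δ so small that (x,h) and s are interior at every minimizer, and
$$KC_1^2\delta<\lambda'-\lambda.\tag{6}$$

### Step 1. Polygons

We choose parameters in this order: τ > 0 small, M = M(τ) as in (12) below, G large, and an integer N large.

Put $g(t)=Ge^{-Mt}$. Let $p_\tau$ be p lowered vertically by C₀τ, where $C_0=1+\operatorname{Lip}(u)\sqrt{L_1^2+2}$. Put $R=\frac12\sum_l2^{-l}|q_l\,\cdot|^2$, with $\{q_l\}$ dense in B.

Consider partitions τ = t₀ < … < tₘ = 1 with m ≤ N, and write $\Delta_i=t_{i+1}-t_i$. Consider points y₀, …, yₘ ∈ Y with yₘ = (x,h) ∈ Π. Minimize (5) over these data and s, now with
$$\mathcal A=\frac{|p_\tau y_0|^2}{2\tau}+\sum_{i<m}\left[\frac{|y_iy_{i+1}|^2}{2\Delta_i}+\frac{\Delta_i}2g(t_i)^2u_+(y_i)^2+\frac{\Delta_i}NR(y_i)+\sqrt N\,\Delta_i^2\right]+\frac{R(y_m)}N.$$
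A minimizer exists, because an interval that degenerates along a minimizing sequence can be deleted. Let γ be its geodesic polygon. Put $L=\sqrt{2\mathcal A}$ and $c=g\cdot(u_+\circ\gamma)$.

Let N → ∞, then G → ∞, then τ → 0. The successive limit problems are:

1. (5) with $\mathcal A=|p_\tau\gamma(\tau)|^2/2\tau+\frac12\int_\tau^1(|\gamma'|^2+c^2)$;
2. the same problem with the term c² replaced by the constraint γ ⊂ E;
3. the original problem (5).

The minima converge at each passage. For the upper bound, take a minimizer of the limit problem and, respectively, sample it on the uniform partition, keep it unchanged, or restrict it to [τ,1]. The lower bound follows from Arzelà–Ascoli and lower semicontinuity of energy. Hence minimizers subconverge to minimizers, and the nonnegative terms that disappear at each passage tend to zero.

We may therefore assume that γ lies well inside B, that yₘ and s are interior, that |xσ(s)| < C₁δ, and that L ∈ [L₀,L₁].

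From now on, o(1) refers to N → ∞ along a subsequence on which the polygons converge. Constants C are independent of N, and ‖·‖ is the norm of L²[τ,1]. We have:

- $\sqrt N\sum\Delta_i^2=o(1)$, so max Δᵢ = o(1);
- $\limsup_N\|c\|\to0$ as G → ∞, with τ and M fixed;
- $\int_\tau^1|\gamma'|^2-L^2\to0$ in the iterated limit.

### Step 2. The vertices are regular

Vary a single vertex yᵢ. By (1), a sum of concave homogeneous functions on $T_i=T_{y_i}Y$ is nonnegative. This sum contains a positive multiple of each $-\langle\log q_l,\cdot\rangle$.

By Lemma 1, each $\log q_l$ has an opposite. The directions of these vectors are dense, so Tᵢ is Euclidean. Also, du is linear on Tᵢ whenever u(yᵢ) > 0. Let νᵢ be its gradient in that case, and put νᵢ = 0 otherwise.

The sum vanishes for every choice of geodesics. Hence the edges and the geodesic [xσ(s)] are unique. The first variations in the interior times vanish. So does the first variation in s, by (1) and the fact that adjacent angles sum to π.

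Now move the vertices to points $y_i^j$, and move the times and s by multiples of ε. Bound the terms of (5) from above using (1), Lemma 3, and
$$u(y_i^j)\le u(y_i)+\langle\nu_i,\log y_i^j\rangle\qquad\text{when }u(y_i)>0.$$
All terms linear in the vectors $\log y_i^j$ and in the parameter shifts cancel exactly. We call twice the limiting coefficient of ε² in the remainder the *second variation*. By minimality it is nonnegative.

Lemma 3 does apply. If only the two ends of one edge move, then all other terms have second variation bounded above, so minimality gives J > −∞.

### Step 3. Linear transport

Fix one representing sequence for every vector of every Tᵢ, using the constant sequence for 0. Lemma 3 gives noncontracting maps $D_i:T_{i+1}\to T_i$ and $D_i^*:T_i\to T_{i+1}$. Put $\beta_i(w)=|D_iw|^2-|w|^2$.

Given $w\in T_k$, propagate it to all vertices, backwards by the $D_i$ and forwards by the $D_i^*$. Let bᵢ ≥ 0 be the increase of its squared norm across edge i. Use this field as a variation, with the times and s fixed. By (4),
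$$0\le C\Big(|w|^2+\sum b_i\Big)-\sum\frac{b_i}{2\Delta_i}.$$
For large N this yields
$$\sum b_i/\Delta_i\le C|w|^2.\tag{7}$$
In particular $\beta_i(w)\le C\Delta_i|w|^2$ for all i and w.

Propagate backwards the n+2 vertices of a regular simplex inscribed in the unit sphere of Tₘ. Their mutual distances do not decrease, and their norms remain 1 + o(1). So they stay close to a regular simplex.

Fix i. Denote these vectors in $T_{i+1}$ by $\xi_k$, and put $\bar\beta_i=\sum_k\beta_i(\xi_k)$. By (7), $\sum\bar\beta_i/\Delta_i\le C$. Noncontraction says that
$$\langle D_iw,D_iw'\rangle-\langle w,w'\rangle\le\tfrac12\big(\beta_i(w)+\beta_i(w')\big).\tag{8}$$
Thus the numbers $S_{kl}=\langle D_i\xi_k,D_i\xi_l\rangle-\langle\xi_k,\xi_l\rangle$ are at most $\bar\beta_i$.

There are weights $a_k$ close to 1 with $\sum a_k\xi_k=0$. For these weights, $\sum a_ka_lS_{kl}\ge0$. Therefore $|S_{kl}|\le C\bar\beta_i$. It follows that some linear isometry $P_i:T_{i+1}\to T_i$ satisfies $|D_i\xi_k-P_i\xi_k|\le C\bar\beta_i$ for all k. Since Dᵢ preserves parallel components, we can correct Pᵢ by a rotation of size $O(\bar\beta_i)$ so that it preserves the velocity of the edge.

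For bounded w, (8) now gives $\langle D_iw-P_iw,P_i\xi_k\rangle\le C(\beta_i(w)+\bar\beta_i)$ for every k. The vectors $P_i\xi_k$ form an almost regular simplex about 0, so
$$|D_iw-P_iw|\le C\big(\beta_i(w)+\bar\beta_i\big).\tag{9}$$
Use the Pᵢ to identify all the Tᵢ with $\mathbb R^{n+1}$.

### Step 4. Equations along the polygon

Let v(t) be piecewise linear, with v(tᵢ) the incoming velocity at yᵢ. At the first vertex this means $v(\tau)=-\tau^{-1}\log_{y_0}p_\tau$. Put ν = νᵢ on $[t_i,t_{i+1})$. Stationarity at the vertices gives
$$v'=gc\nu+o(1)\quad\text{uniformly}.$$
In particular v is bounded.

The function u∘γ is concave on each edge. At tᵢ its slope jumps upwards by at most $C\Delta_i(u_+(y_i)+1/N)$. So its derivative has uniformly bounded variation. It follows that (u∘γ)′ = ν·v + o(1) in L² on the union of the edges with u(yᵢ) > 0. On the other edges c = o(1).

Consequently e := |v|² − c² satisfies e′ = 2Mc² + o(1) in L². By Step 1, sup|e − L²| is arbitrarily small when τ is small and G, N are large.

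If c(τ) ≤ 1, then |v(τ)|² ≤ L₁² + 2, and the choice of C₀ gives u(y₀) ≥ τ. Otherwise u(y₀) > 1/G. So the limit U of the functions u∘γ satisfies
$$U(\tau)>0,\qquad U''\le CU_+.$$
Either U > 0 on [τ,1], or U has a first zero $t_*$. In the second case, comparison with y″ = Cy gives $U(t)\ge C^{-1}(t_*-t)$ on $[\tau,t_*]$. The slope at $t_*$ is then negative. Since U is concave where it is negative, U < 0 on $(t_*,1]$.

In both cases, the edges with u(yᵢ) = 0 have total duration o(1), and
$$c'=g\,\nu\cdot v-Mc+o(1)\quad\text{in }L^2.$$

### Step 5. The second variation

Let $W:[\tau,1]\to\mathbb R^{n+1}$ and a: [τ,1] → ℝ be bounded and Lipschitz, uniformly in N, with a(τ) = a(1) = 0. Put Z = W + av. Move yᵢ along the sequence representing Zᵢ = Z(tᵢ), and replace tᵢ by tᵢ + εa(tᵢ). Write $\Delta a=a(t_{i+1})-a(t_i)$ and $v_i=v(t_{i+1})$.

By (4), the kinetic term of edge i contributes at most
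$$\frac{|D_iZ_{i+1}-Z_i-v_i\Delta a|^2-\frac12\beta_i(Z_{i+1})}{\Delta_i}+\frac{K\Delta_i}2\big(|Z_i\wedge v_i|^2+|Z_{i+1}\wedge v_i|^2\big).$$
We have $Z_{i+1}-Z_i-v_i\Delta a=O(\Delta_i)$. By (7) and (9), replacing Dᵢ by the identity in the square therefore costs at most $C(\beta_i(Z_{i+1})+\bar\beta_i)$. The negative term absorbs the first part of this cost, and $\sum\bar\beta_i=o(1)$. So the kinetic terms contribute at most
$$\int_\tau^1\big(|W'+av'|^2+K|W\wedge v|^2\big)+o(1).$$

Where u(yᵢ) > 0, the second variation of the potential term is bounded by that of
$$\tfrac12(\Delta_i+\varepsilon\Delta a)\,e^{-2M\varepsilon a}\,(c+\varepsilon g\,\nu\cdot Z)^2,$$
with the functions evaluated at tᵢ. This equals
$$\Delta_i(H^2-2MacH-M^2a^2c^2)+2cH\,\Delta a,\qquad H=g\,\nu\cdot Z-Mac.$$
By Step 4 we may replace H by gν·W + ac′, with error o(1) in L².

The other vertices, the R-terms and the mesh penalty contribute o(1). Hence the second variation of $\mathcal A$ is at most I + o(1), where
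$$I=\frac2\tau|W(\tau)|^2+\int_\tau^1\Big[|W'+av'|^2+K|W\wedge v|^2+H^2+2Hc(a'-Ma)-M^2c^2a^2\Big]$$
and now H = gν·W + ac′. The first variation of $\mathcal A$ is W(1)·v(1) + o(1). So the second variation of $\Phi(\mathcal A)-\chi(h)$ is at most Q + o(1), where
$$Q=\Phi' I+\Phi''\,(W(1)\cdot v(1))^2-\lambda W_h(1)^2.\tag{10}$$

### Step 6. Test fields

For A₀ ⊥ v(τ) and b ∈ ℝ, solve the linear system
$$A'=g\alpha\nu,\qquad\alpha'=g\,\nu\cdot A,\qquad A(\tau)=A_0,\quad\alpha(\tau)=0.$$
It preserves the Lorentzian norm: |A|² − α² = |A₀|². The function μ = A·v − αc satisfies μ(τ) = 0 and μ′ = Mαc + o(1) in L². Hence sup|μ| ≤ M‖α‖‖c‖ + o(1).

Put φ(t) = sn(Lt)/L and ψ(t) = t − τ, and define
$$W=\varphi A+b\psi v,\qquad\zeta=\varphi\alpha+b\psi c.$$
Call (A₀,b) *admissible* if ζ(1) = 0. Admissible pairs form a vector space of dimension at least n. For a bounded admissible pair and a small ω > 0, fixed before N, set
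$$a=-\zeta/\max(c,\omega).$$
Then a(τ) = a(1) = 0, as Step 5 requires.

On {c > ω} we have ζ = −ca. Differentiate this identity and use Step 4. Up to o(1) in L², we get
$$W'+av'=\varphi'A+bv,\qquad c(a'-Ma)=-H-S,$$
where $S=(\varphi'-M\varphi)\alpha+(1-2M\psi)bc$. Since −H² − 2HS ≤ S², the integrand of I is bounded there, up to o(1) in L¹, by
$$|\varphi'A+bv|^2+K\varphi^2|A\wedge v|^2+S^2-M^2\zeta^2.\tag{11}$$

We check that using (11) on all of [τ,1] costs at most Cω + o(1), with C independent of ω. Only the case where $t_*$ exists needs attention.

On $[t_*,1]$ we have c = o(1) uniformly, and ν, c′ = o(1) in L². Since ζ(1) = 0, also α, ζ, a = o(1) there. So on this interval the integrand agrees with (11) up to o(1) in L¹.

Next, ζ is uniformly Lipschitz, so the lower bound for U gives |ζ| ≤ Cc + o(1) on $[\tau,t_*]$. Thus a, ca′ and both integrands are bounded independently of ω, for large N. The set $\{t<t_*:c\le\omega\}$ has measure at most Cω + o(1). This completes the check.

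Substitute |A|² = |A₀|² + α², |v|² = e + c² and A·v = μ + αc into (11), and discard the term −Kφ²μ². The terms α²c² cancel. What remains is
$$(\varphi'^2+Ke\varphi^2)|A_0|^2+eb^2+(2\varphi'^2+Ke\varphi^2-2M\varphi\varphi')\alpha^2,$$
plus multiples of bμ, bαc, b²c², |A₀|²c² and μαc, with coefficients bounded independently of G. For ‖c‖ ≤ 1, these extra terms have integral at most
$$C_\tau\|c\|\big(|A_0|^2+b^2+\|\alpha\|^2\big)+o(1),$$
where $C_\tau$ is independent of G.

Since φφ′ ≥ τ on [τ,1], we can choose M = M(τ) so that
$$2\varphi'^2+K(L_1^2+1)\varphi^2-2M\varphi\varphi'\le-1\tag{12}$$
on [τ,1], for all L ∈ [L₀,L₁].

We have $\int_0^1(\varphi'^2+KL^2\varphi^2)=\varphi(1)\operatorname{cs}L$ and φ(τ)²/τ = O(τ). Because ζ(1) = 0, at t = 1 we may compute |W|² as |W|² − ζ², and W·v as W·v − ζc. This gives
$$\begin{aligned}I&\le\varphi(1)\operatorname{cs}L\,|A_0|^2+L^2b^2-\|\alpha\|^2+\mathrm{err},\\|W(1)|^2&=\varphi(1)^2|A_0|^2+L^2b^2+\mathrm{err},\\(W(1)\cdot v(1))^2&=L^4b^2+\mathrm{err}.\end{aligned}$$
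Here $|\mathrm{err}|\le\vartheta(|A_0|^2+b^2+\|\alpha\|^2)+C\omega+o(1)$. The number ϑ is arbitrarily small if τ is small and then G is large.

Finally, Φ′ = φ(1) ≥ 1 and Φ″ = (cs L − φ(1))/L². So the first two terms of (10) sum to at most cs L·|W(1)|² − ‖α‖² + err. Since cs L₁ < λ, we can fix τ, G and a constant c₀ > 0 such that
$$Q\le\lambda|W_x(1)|^2-c_0(|A_0|^2+b^2)+C\omega+o(1).\tag{13}$$
This estimate is uniform over bounded sets of admissible pairs.

### Step 7. The contradiction

First keep s fixed and take |A₀|² + b² = 1. For small ω and large N, minimality, (1) and (13) give
$$0\le(\lambda+C/\delta)|W_x(1)|^2-c_0/2.$$
Thus the linear map $(A_0,b)\mapsto W_x(1)\in T_xX$ is injective on admissible pairs. By dimension it is bijective, and its inverse is bounded independently of N and ω.

Now also replace s by s + ε. Apply Lemma 3 to x and σ(s), with w′ = σ′(s). Choose w with $w^\parallel=w'^\parallel$, and with $w^\perp$ of length $|w'^\perp|$ in the direction of $D^\perp$. Then |w| = 1, and (3) gives J ≤ KC₁²δ².

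Take the admissible pair with $W_x(1)=w$. Minimality and (13) give
$$0\le\lambda+KC_1^2\delta-\lambda'+C\omega+o(1).$$
For small ω and large N this contradicts (6). ∎

## 4. Proof of Theorem A

Let p₁, p₂, p₃ ∈ Γ and put $d_k=d(p_k,\cdot)$. In this section $R=\frac12\sum_l2^{-l}|q_l\,\cdot|^2$, where $\{q_l\}$ is now dense in B ∩ {u > 0}. Part (a) of the next lemma is our version of the rigidity in [SSW].

**Lemma 5.** *Let $z_0\notin\{p_1,p_2,p_3\}$ be a local minimum on Γ of Ψ(d₁,d₂,d₃) + ηR. Assume that η > 0, that Ψ is smooth with positive first partials $\Psi_k$ at this point, and that $\Gamma_{z_0}$ is CBB(0).*

*(a) The cone $T_{z_0}Y$ is Euclidean, and du = ⟨ν,·⟩ is linear. All unit-speed shortest paths from $p_k$ arrive with the same blown-up velocity $v_k\in\nu^\perp$. Moreover,*
$$\sum\Psi_kv_k+\eta\nabla R=-\mu\nu\qquad\text{for some }\mu>0.\tag{14}$$

*(b) For every unit vector ζ ⊥ ν,*
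$$\sum_k\Psi_k\frac{\operatorname{cs}d_k}{\operatorname{sn}d_k}\big(1-\langle v_k,\zeta\rangle^2\big)+\sum_{k,l}\Psi_{kl}\langle v_k,\zeta\rangle\langle v_l,\zeta\rangle+C\eta\ge0,\tag{15}$$
*where C depends only on B and K.*

*Proof.* (a) Choose shortest paths from z₀ to the $p_k$, with blown-up directions $\xi_k$. By (1) and (2), on $\Gamma_{z_0}$ we have
$$-\sum_k\Psi_k\langle\xi_k,\cdot\rangle_{\Gamma_{z_0}}-\eta\sum_l2^{-l}\langle\log q_l,\cdot\rangle_{T_{z_0}Y}\ge0.$$

The terms of the first sum are concave on $\Gamma_{z_0}$. So are those of the second. To see this, note that $du(\log q_l)\ge u(q_l)>0$. Apply Lemma 2(b) in the tangent cone to the point $t\log q_l$, divide by t, and let t → ∞.

The cone $\Gamma_{z_0}$ has no boundary, since it is homeomorphic to a tangent cone of X. By Lemma 1(a), the displayed sum vanishes and all its terms are affine.

The directions of the vectors $\log q_l$ are dense among the directions with du ≥ 0. So for each unit $\xi\in\Gamma_{z_0}$, the ambient product ⟨ξ,·⟩ is affine on $\Gamma_{z_0}$. By Lemma 1(b), ξ has an ambient opposite that lies in $\Gamma_{z_0}$.

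Projecting to the tangent cone of X, we see that this cone is Euclidean. We also see that df is odd. Being concave, df is linear.

With $v_k=-\xi_k$, the vanishing of the sum gives (14). Here μ > 0 because ⟨∇R,ν⟩ < 0. Changing one of the three paths while keeping the other two shows that each $v_k$ is unique.

(b) Fix k. Write $p=p_k$, $v=v_k$, L = d(p,z₀) and z₀ = (x₀,h₀).

*Claim.* Let zᵢ → z₀ with u(zᵢ) < 0, and let γᵢ be unit-speed shortest paths in E from p to zᵢ. Then their final vertical velocities tend to $v_h$.

We may assume that γᵢ converges to a shortest path γ from p to z₀. Given δ > 0, choose q with u(q) > 0, joined to z₀ by a unique geodesic whose direction is within δ of v.

By Lemma 2(b), the functions |qγᵢ|² are uniformly semiconcave. Their final derivatives are therefore bounded above by backward difference quotients, up to an error proportional to the step. Pass to γ and then let the step tend to zero. We find that the final derivatives of |qγᵢ| have upper limit at most −cos δ.

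The last piece of γᵢ is a geodesic of Y. Its backward direction thus makes an angle at least π − δ − o(1) with [zᵢq]. Since Y = X×ℝ, the vertical velocities of γᵢ and [zᵢq] differ by at most δ + o(1). The vertical velocity of [zᵢq] tends to a number within δ of $v_h$. This proves the claim.

Now fix δ > 0 and put
$$\lambda=\operatorname{cs}L+\delta,\qquad\chi(h)=(v_h\operatorname{sn}L-\delta)(h-h_0)+\tfrac\lambda2(h-h_0)^2.$$
By the claim and the first variation inequality, moving downwards strictly decreases md d(p,·) − χ at all points of {u < 0} near z₀. So Proposition 4 applies, and the corresponding function F is λ-concave near x₀.

For z = (x,f(x)) near z₀, put
$$Z=(\log_{x_0}x,\ f(x)-h_0),\qquad\mathcal D=\langle\nu,Z\rangle=df(\log_{x_0}x)-(f(x)-h_0)\ge0.$$
Use $F(x)\le F(x_0)+dF(\log x)+\frac\lambda2|x_0x|^2$, and bound dF by (2). The result is
$$\operatorname{md}d(p,z)\le\operatorname{md}L+\operatorname{sn}L\,\langle v,Z\rangle+\tfrac\lambda2|Z|^2+\delta\mathcal D.$$
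Since δ is arbitrary,
$$d(p,z)\le L+\langle v,Z\rangle+\frac{\operatorname{cs}L}{2\operatorname{sn}L}\big(|Z|^2-\langle v,Z\rangle^2\big)+o(|Z|^2+\mathcal D).$$

Insert these three bounds, together with (1) for R, into the function being minimized. By (14), the linear terms sum to $-\mu\mathcal D$, which absorbs the errors $o(\mathcal D)$. Divide by |Z|² and let z → z₀ in the direction ζ. This gives (15). ∎

**Lemma 6.** *If $\Gamma_z$ is CBB(0) for every z in an open subset of Γ, then that subset locally has curvature ≥ κ.*

*Proof.* Take p₁, p₂, p₃ close to a point of the subset. Let γ: [0,ℓ] → Γ be a unit-speed shortest path from p₁ to p₂. Let θ₀ solve θ₀″ = 1 + Kθ₀, with the same endpoint values as md d₃∘γ. The point-on-side comparison we must prove is md d₃∘γ ≥ θ₀.

Suppose it fails, and put θ(s) = θ₀(s) − δs(ℓ−s). For small δ, η > 0, the function md d₃ − θ(d₁) + ηR is negative somewhere on γ. We also arrange Cη < δ, with C as in (15). On [0,ℓ] we have θ″ ≥ 1 + Kθ + 2δ.

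Take a compact ball in the given subset whose interior contains all shortest paths from p₁ to p₂. On this ball, minimize
$$\Lambda(d_1+d_2-\ell)+\operatorname{md}d_3-\theta(d_1)+\eta R.$$
As Λ → ∞, the minimizers subconverge to a point where d₁ + d₂ = ℓ and md d₃ < θ(d₁).

This point is not p₁ or p₂. It is not p₃ either: in that case the model triangle would be degenerate, and θ₀(d₁(p₃)) = 0. So Lemma 5 applies for large Λ. At the minimizer we also have cs d₃ < θ″(d₁) − 2δ.

The tangential part of (14) gives |v₁ + v₂| = O(1/Λ). Take ζ = v₁ in (15). The terms containing Λ contribute O(1/Λ), and md d₃ contributes cs d₃. Therefore
$$0\le O(1/\Lambda)+\operatorname{cs}d_3-\theta''(d_1)+C\eta\le O(1/\Lambda)-\delta,$$
a contradiction. ∎

*Proof of Theorem A.* We use induction on n. For n = 1 the graph is a curve, and there is nothing to prove. For n ≥ 2, Lemma 6 reduces the theorem to showing that each $\Gamma_z$ is CBB(0). This cone is the graph of the concave homogeneous function $F=d_xf$ on $T=T_xX$.

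At any w ∈ T other than the vertex, $T_wT=\mathbb R\times T'$, where T′ is an (n−1)-dimensional CBB(0) cone without boundary. Homogeneity gives $d_wF(t,w')=at+F'(w')$, with F′ concave. After a rotation of the (t,h)-plane, the graph of $d_wF$ becomes
$$\mathbb R\times\operatorname{graph}\big(F'/\sqrt{1+a^2}\big).$$
By induction and globalization, this space is CBB(0).

Lemma 6, applied over T, shows that $\Gamma_z$ locally has curvature ≥ 0 away from its vertex. So its link locally has curvature ≥ 1. This link is compact, connected and of dimension n−1.

If n ≥ 3, globalization shows that the link is CBB(1) with diameter at most π. If n = 2, the link is a circle. It bounds the two-dimensional CBB(1) space of directions of the convex cone $\{d_zu\ge0\}$, so its length is at most 2π [P07, 3.3.5]. In both cases $\Gamma_z$ is CBB(0). ∎

## 5. Proof of Theorem B

We need three more known facts.

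- The intrinsic and ambient metrics of an extremal subset, such as ∂X, are locally bi-Lipschitz equivalent [PP], [P07, §4.1]. Its components are therefore complete finite-dimensional length spaces.
- For ρ = dist(·,∂X), we have (sn ρ)″ ≤ K sn ρ in the interior of X [P07, 3.3.1]. This holds along all geodesics, because an open geodesic segment either avoids ∂X or lies in it.
- Near any point there is a Lipschitz (−1)-concave function with a strict maximum at that point. This is Perelman's construction; see [P07, §7] and [Ne]. At a boundary point, apply it in the double.

**The boundary, κ ≤ 0.** We approximate a piece of ∂X×ℝ by complete graphs. A similar cut-off appears in [Le, §4].

Fix x₀ ∈ ∂X and a function ψ as in the third fact, normalized by ψ(x₀) = δ. Take δ > 0 so small that 3Kδ ≤ 1 and that {ψ ≥ 0} is a compact convex neighborhood inside the domain of ψ. On this neighborhood put, for ε > 0,
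$$f_\varepsilon=\psi+\min\{0,\ \varepsilon^{-1}\operatorname{sn}\rho-2\delta\}.$$
Where sn ρ < 3δε, both branches of $f_\varepsilon$ are concave. Where sn ρ > 2δε, we have $f_\varepsilon=\psi$. Hence $f_\varepsilon$ is concave. It is negative on ∂X.

Let $\Gamma^\varepsilon$ be the graph of the concave function $\log f_\varepsilon$ over the convex open set $\{f_\varepsilon>0\}$. This graph is closed in X×ℝ, so it is complete. By Theorem A and globalization it is CBB(κ).

Put h₀ = log(δ/2), and choose a closed ball B about (x₀,h₀) on which $e^h<\psi$. Then
$$E_\varepsilon:=B\cap\{f_\varepsilon\le e^h\}=B\cap\{\operatorname{sn}\rho\le\varepsilon(2\delta-\psi+e^h)\}.$$
These sets contain B ∩ (∂X×ℝ) and converge to it as ε → 0.

Let z, z′ ∈ ∂X×{h₀} be close to (x₀,h₀). Move from each towards a nearby interior point, and stop at the first zero of $f_\varepsilon-e^h$. This gives points $z_\varepsilon,z'_\varepsilon\in\Gamma^\varepsilon$, joined to z and z′ within $E_\varepsilon$ by paths whose lengths tend to zero.

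A shortest path in $E_\varepsilon$ from $z_\varepsilon$ to $z'_\varepsilon$ stays in the interior of B, because it is short. Since $f_\varepsilon-e^h$ is concave, the argument of Lemma 2(a) shows that this path lies in $\Gamma^\varepsilon$. Hence
$$\limsup_{\varepsilon\to0}d_{\Gamma^\varepsilon}(z_\varepsilon,z'_\varepsilon)\le d_{\partial X}(z,z').$$
Conversely, shortest paths in $\Gamma^\varepsilon$ between these points subconverge to paths in ∂X×ℝ. Lower semicontinuity of length shows that the distances converge to $d_{\partial X}(z,z')$.

The four-point comparison passes to the limit. So ∂X has curvature ≥ κ near x₀, and globalization finishes this case.

**The boundary, κ > 0.** Rescale so that κ = 1. The Euclidean cone over X is CBB(0), and its boundary is the cone over ∂X. By the previous case and the cone criterion, ∂X locally has curvature ≥ 1. Globalization applies again. If dim X = 2, the usual diameter convention also holds, because ∂X has length at most 2π [P07, 3.3.5].

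**Faces.** Let F ≠ ∂X be a face, and let F′ be the closure of ∂X∖F. Then F′ is an extremal subset of codimension one [PP], with more than one point. By Mitsuishi's partial gluing theorem [Mi, Corollary 1.3], two copies of X glued along such a subset form a CBB(κ) space X′.

Away from the two copies of F, the space X′ is locally isometric to the full double of X. So it has no boundary points there. On the other hand, ∂X′ is closed and contains both copies of F∖F′, which is dense in F. Thus ∂X′ is the union of the two copies of F.

The folding map ∂X′ → F is a retraction that does not increase lengths. So F embeds isometrically in ∂X′ with respect to the intrinsic metrics, and it inherits the four-point comparison. ∎

## References

- **[AKP]** S. Alexander, V. Kapovitch, A. Petrunin, *An optimal lower curvature bound for convex hypersurfaces in Riemannian manifolds*, Illinois J. Math. 52 (2008).
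- **[BBI]** D. Burago, Yu. Burago, S. Ivanov, *A Course in Metric Geometry*, AMS, 2001.
- **[BGP]** Yu. Burago, M. Gromov, G. Perelman, *A. D. Alexandrov spaces with curvature bounded below*, Russian Math. Surveys 47 (1992).
- **[Bu]** S. Buyalo, *Shortest paths on convex hypersurfaces of a Riemannian space*, Zap. Nauchn. Sem. LOMI 66 (1976).
- **[CDM]** J. Cao, B. Dai, J. Mei, *An optimal extension of Perelman's comparison theorem for quadrangles and its applications*, arXiv:0712.3221.
- **[Fu]** T. Fujioka, *Alexandrov spaces are CS sets*, arXiv:2404.14587.
- **[GMP]** K. Grove, A. Moreno, P. Petersen, *The boundary conjecture for leaf spaces*, Ann. Inst. Fourier 69 (2019).
- **[Le]** N. Lebedeva, *The boundary conjecture for smoothable Alexandrov spaces*, arXiv:2611.30860.
- **[LV]** N. Lebedeva, P. Vorobyeva, *Boundaries and deformations of polyhedral Alexandrov spaces*, arXiv:2611.41184.
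- **[Mi]** A. Mitsuishi, *Self and partial gluing theorems for Alexandrov spaces with a lower curvature bound*, arXiv:1606.02578.
- **[Ne]** A. Nepechiy, *Toward canonical convex functions in Alexandrov spaces*, preprint, 2019.
- **[Per]** G. Perelman, *Alexandrov spaces with curvatures bounded from below II*, preprint, 1991.
- **[PP]** G. Perelman, A. Petrunin, *Extremal subsets in Aleksandrov spaces and the generalized Liberman theorem*, Algebra i Analiz 5 (1993).
- **[P97]** A. Petrunin, *Applications of quasigeodesics and gradient curves*, in Comparison Geometry, MSRI Publ. 30, 1997.
- **[P98]** A. Petrunin, *Parallel transportation for Alexandrov space with curvature bounded below*, Geom. Funct. Anal. 8 (1998).
- **[P07]** A. Petrunin, *Semiconcave functions in Alexandrov's geometry*, Surv. Differ. Geom. 11 (2007); arXiv:1304.0292.
- **[SSW]** X. Su, H. Sun, Y. Wang, *Rigidity theorems for glued spaces being suspensions, cones and joins in Alexandrov geometry with curvature bounded below*, arXiv:1309.0912.
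- **[ZZ]** H.-C. Zhang, X.-P. Zhu, *Yau's gradient estimates on Alexandrov spaces*, arXiv:1012.4233.
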